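\documentclass[a4paper,12pt]{article}

\usepackage[T1]{fontenc}
\usepackage{palatino}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsfonts,amsthm}

\newtheorem{theor}{Theorem}[section]
\newtheorem{prop}[theor]{Proposition}
\newtheorem{lemma}[theor]{Lemma}
\newtheorem{defin}[theor]{Definition}

\def\beginProof{\par{\bf Proof. }}
\def\endProof{\ ${\bf Q.E.D.}$\par}
\def\mZ{\mathbb{Z}}
\def\mN{\mathbb{N}}
\def\mQ{\mathbb{Q}}
\def\mC{\mathbb{C}}
\def\mP{\mathbb{P}}
\def\CO{{\mathcal O}}
\def\CX{{\mathcal X}}
\def\CG{{\mathcal G}}
\def\CK{{\mathcal K}}
\def\CN{{\mathcal N}}
\def\CA{{\mathcal A}}
\def\CT{{\mathcal T}}
\def\fS{{\mathfrak S}}
\def\fM{{\mathfrak M}}
\def\fp{{\mathfrak p}}
\def\fq{{\mathfrak q}}
\def\tb{\tau_{\rm BCOV}}
\def\ac{\widehat{\rm c}}
\def\mtr#1{\overline{#1}}
\def\et{\textrm{\rm\'et}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Vol}{Vol}
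\DeclareMathOperator{\Td}{Td}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\len}{length}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\Gr}{Gr}

\title{On the BCOV invariants of derived equivalent Calabi-Yau threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Maillot and R\"ossler showed that the BCOV invariants of two derived equivalent Calabi-Yau threefolds agree up to the absolute value of an unspecified algebraic factor. We prove that, over any regular arithmetic base where both threefolds are smooth, this factor is a root of a unit times the fourth power of the ratio of the orders of the first homology groups. We deduce that the BCOV invariant is not a derived invariant.
\end{abstract}

\parindent=0pt
\parskip=5pt

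\section{Introduction}

Let $Y$ be a smooth projective threefold over $\mC$. We say that $Y$ is Calabi-Yau if $\omega_Y\simeq\CO_Y$ and $H^1(Y,\CO_Y)=H^2(Y,\CO_Y)=0$. The first homology group of $Y$ is then finite and we put
$$
a(Y):=\#H_1(Y(\mC),\mZ)=\#\Pic(Y)_{\rm tors}.
$$

Following the physicists Bershadsky, Cecotti, Ooguri and Vafa \cite{BCOV}, Fang, Lu and Yoshikawa \cite{FLY} attached to $Y$ a positive real number $\tb(Y)$ (see Definition \ref{def} below), which was conjectured to be a birational invariant. Maillot and R\"ossler \cite[Th. 1.1]{MR} considered two Calabi-Yau threefolds $X,X'$ over a field $L\subseteq\mC$ which become birational, or derived equivalent, over $\mC$. Given finitely many embeddings $\iota:L\hookrightarrow\mC$, they found $n\in\mN^*$ and $\alpha\in L^*$ such that $\tb(X_\iota)/\tb(X'_\iota)=\sqrt[n]{|\iota(\alpha)|}$ for each of them. Here and below, derived equivalent means that the bounded derived categories of coherent sheaves are equivalent as triangulated $\mC$-linear categories.

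The birational case has since been settled. The invariant was extended to all dimensions by Eriksson, Freixas i Montplet and Mourougane \cite{EFM1}, and Fu and Zhang \cite{FZ} proved that birational Calabi-Yau manifolds have the same invariant. Now birational Calabi-Yau threefolds are derived equivalent \cite{Br}, and mirror symmetry suggests that the B-model depends only on the derived category. So one is led to ask whether $\alpha=1$ will also do in the derived case.

We show in this note that the answer is no, and we determine $\alpha$ up to a unit.

Two families of non-birational, derived equivalent pairs appear in the statement. A general five-dimensional space of symmetric forms on $\mC^5$ defines a \emph{Reye congruence} and a \emph{double quintic symmetroid}, which are derived equivalent by Hosono and Takagi \cite{HT1}. A general seven-dimensional space of alternating forms on $\mC^7$ defines linear sections of $\Gr(2,7)$ and of the Pfaffian variety, which are derived equivalent by Borisov and C\u{a}ld\u{a}raru \cite{BC}. The definitions are recalled in Sections \ref{secB} and \ref{secC}.

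\begin{theor}\label{mainth}
{\rm (A)} Let $S$ be a regular integral scheme, flat and quasi-projective over $\mZ$, and let $\sigma:L\hookrightarrow\mC$ be an embedding of its function field. Let $\CX$ and $\CX'$ be smooth projective $S$-schemes, with generic fibres $X$ and $X'$. Suppose that $X_\sigma$ and $X'_\sigma$ are derived equivalent Calabi-Yau threefolds. Then there exist $n\in\mN^*$ and a unit $\alpha\in\Gamma(S,\CO_S)^*$ such that for all $s\in S(\mC)$,
$$
\frac{\tb(\CX_s)}{\tb(\CX'_s)}=\Big(\frac{a(X'_\sigma)}{a(X_\sigma)}\Big)^4\cdot\sqrt[n]{|\alpha(s)|}.
$$

{\rm (B)} If $X$ is a smooth three-dimensional Reye congruence and $Y$ is the associated double quintic symmetroid, then
$$
\tb(Y)=16\cdot\tb(X).
$$
In particular, $\tb$ is not a derived invariant of Calabi-Yau threefolds.

{\rm (C)} If $(X,Y)$ is a smooth Pfaffian-Grassmannian pair, then $\tb(X)=\tb(Y)$.
\end{theor}

Any pair of threefolds over a subfield of $\mC$ comes from a pair of smooth families over some $S$. So (A) contains the theorem of Maillot and R\"ossler, without the finiteness restriction on the set of embeddings. If $X$ and $X'$ are defined over $\mQ$ and have smooth projective models over $\mZ[1/N]$, it says that
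$$
\frac{a(X_\mC)^4\,\tb(X_\mC)}{a(X'_\mC)^4\,\tb(X'_\mC)}=\prod_{p\mid N}p^{r_p}\qquad\textrm{with }r_p\in\mQ.
$$
Notice that (A) puts no condition on the residue characteristics or on the ramification of $S$, and that the equivalence need not extend over $S$. The proof of (B) uses the prime $2$.

The proofs go as follows. As in \cite{MR}, the arithmetic Riemann-Roch theorem expresses $\tb$ through $L^2$-norms, which a Fourier-Mukai functor preserves, and an algebraic quantity $\gamma$. The valuation of $\gamma$ at a place of good reduction is a weighted sum of the lengths of the torsion in Hodge cohomology. The main point (Proposition \ref{key}) is that this sum becomes a derived invariant once twice the valuation of $a$ is added to it. We prove this by reading the corrected sum off the topological negative cyclic homology of the model, with the help of the filtration of Bhatt, Morrow and Scholze \cite{BMS2}. For (B) and (C) we construct smooth models in every characteristic and show that $\alpha$ is constant.

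Several earlier works suggested this approach. Schnell \cite{Sc} showed that $a$ is not a derived invariant, and Addington \cite{Ad} that its product with the order of the torsion of $H^3$ is one. Addington and Bragg \cite{AB} found that derived equivalences can change Hodge numbers in characteristic $p$. Topological Hochschild homology is used to study derived categories in \cite{AnB} and \cite{Ma}, and the idea of measuring Hodge lattices by $p$-adic Hodge theory underlies Kato's heights of motives \cite{Ka}.

{\bf Remark.} We expect that $a(Y)^4\,\tb(Y)$ is a derived invariant, in other words that one may always take $\alpha=1$ in (A). We do not prove this in general: statement (A) gives no information at the primes which are invertible on $S$.

\section{The invariant $\tb$ over an arithmetic base}\label{secarr}

Let $Y$ be a complex Calabi-Yau threefold with a K\"ahler metric and let $\eta$ be a non-zero holomorphic $3$-form. Let $\varphi:=|\eta|^2/\|\eta\|^2$ be the quotient of the squares of its pointwise and $L^2$ norms. Put
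$$
\CA:=\exp\Big(-\frac1{12}\int_Y\log(\varphi)\,{\rm c}_3(\mtr\Omega^\vee)\Big),\qquad
\CT:=\prod_{i,q}(\det\Delta^{i,q})^{(-1)^{i+q}iq},
$$
where $\det\Delta^{i,q}$ is the regularised determinant of the Dolbeault Laplacian on $(i,q)$-forms. Let $\Vol_{L^2}(H^2(Y,\mZ))$ be the Gram determinant of a basis of $H^2(Y,\mZ)$ modulo torsion.

\begin{defin}\label{def}
$\tb(Y):=\CA\cdot\CT\cdot\Vol(Y)^{-3}\cdot\Vol_{L^2}(H^2(Y,\mZ))^{-1}$.
\end{defin}

This number is independent of the metric and is continuous in families \cite[Sec. 4]{FLY}. The normalisations found in the literature differ by factors which depend only on the Hodge numbers. These factors do not affect Theorem \ref{mainth}, because the Hodge numbers of $Y$ are determined by its Hochschild homology.

Now let $f:\CX\to S$ be as in (A), and let $\chi$ be the Euler characteristic of $X_\sigma$. The fibres of $f$ are geometrically integral and $\omega:=\Omega^3_{\CX/S}$ is trivial on $X$. Hence $f_*\omega$ is a line bundle and $\omega=f^*f_*\omega$. Fix a conjugation-invariant K\"ahler metric on $\CX(\mC)$. We give $f_*\omega$ its $L^2$-metric. The line bundle
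$$
\lambda:=\bigotimes_i\big(\det Rf_*\Omega^i_{\CX/S}\big)^{(-1)^ii}
$$
carries the Quillen metric $h_Q=\CT\cdot h_{L^2}$ (the letter $h$ refers to squared norms). The next lemma is the computation of \cite[Sec. 2]{MR}, carried out over $S$; see also \cite[Th. 2.3]{EFM2}.

\begin{lemma}\label{arr}
For some $m\in\mN^*$, there is an isomorphism $\mu:(f_*\omega)^{m\chi}\to\lambda^{12m}$ of line bundles on $S$, which is an isometry when $\lambda$ is given the metric $\CA\cdot h_Q$.
\end{lemma}
\beginProof
If $x_1,x_2,x_3$ are the Chern roots of $\Omega^\vee$ and $c_j$ are its Chern classes, we have the identity of power series
$$
\Td(\Omega^\vee)\sum_i(-1)^ii\ch(\Omega^i)=-\sum_j\frac{x_1x_2x_3}{e^{x_j}-1}
=-c_2+\frac32c_3-\frac1{12}c_1c_3+\textrm{terms of degree $>4$}.
$$
Apply the arithmetic Riemann-Roch theorem \cite[Th. 7]{GS}. The $R$-genus contributes a multiple of the integral of $c_1c_2$ over the fibres, which is zero. Thus
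$$
\ac_1(\lambda,h_Q)=\frac1{12}f_*\big(\ac_1(\mtr\omega)\,\ac_3(\mtr\Omega^\vee)\big)
$$
in $\widehat{\rm CH}{}^1(S)_\mQ$. Since $\ac_1(\mtr\omega)=f^*\ac_1(f_*\mtr\omega)+(0,-\log\varphi)$, the projection formula gives $12\,\ac_1(\lambda,\CA h_Q)=\chi\,\ac_1(f_*\mtr\omega)$. Finally, $\ac_1$ identifies $\widehat{\rm CH}{}^1(S)$ with the group of isometry classes of hermitian line bundles on $S$.
\endProof

\begin{defin}\label{split}
A Calabi-Yau threefold $Z$ over a field $F$ of characteristic $0$, with second Betti number $r$, is \emph{split} if $\Pic(Z)=\Pic(Z_{\mtr F})$ and if there are line bundles $D_1,\dots,D_r$ and $1$-cycles $C_1,\dots,C_r$ on $Z$ such that $(D_i\cdot C_j)$ is the identity matrix.
\end{defin}

The $D_i$ then form a basis of $\Pic(Z)$ modulo torsion, and $Z$ remains split over every extension of $F$. On a complex Calabi-Yau threefold we have $\Pic=H^2(\cdot,\mZ)$, and $H^4(\cdot,\mZ)$ is generated by classes of curves by a theorem of Voisin \cite{Vo}. By specialisation, $X$ therefore becomes split over a finite extension $F$ of $L$.

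Choose generators $\eta$ of $H^0(X_F,\Omega^3)$ and $\beta$ of $\det H^1(X_F,\Omega^2)$. Put $d:={\rm c}_1(D_1)\wedge\dots\wedge{\rm c}_1(D_r)\in\det H^1(X_F,\Omega^1)$. Serre duality provides dual generators $\beta^\vee$, $d^\vee$ and $1^\vee$ of the determinants of $H^2(X_F,\Omega^1)$, $H^2(X_F,\Omega^2)$ and $H^3(X_F,\Omega^3)$. We define a generator $\varepsilon$ of $\lambda_F$ and an element $\gamma\in F^*$ by
\begin{equation}\label{gamma}
\varepsilon:=d\otimes(\beta^\vee)^{-1}\otimes\beta^{-2}\otimes(d^\vee)^2\otimes\eta^{-3}\otimes(1^\vee)^3,
\qquad\mu(\eta^{m\chi})=\gamma\cdot\varepsilon^{12m}.
\end{equation}
Let $\iota:F\hookrightarrow\mC$ be an embedding. As Serre duality respects the $L^2$-metrics, we have
$$
h_{L^2}(\varepsilon)=\Vol_{L^2}(H^2(X_\iota,\mZ))^{-1}\Vol(X_\iota)^{-3}\,\|\beta\|_\iota^{-2}\,\|\eta\|_\iota^{-6}
$$
up to a factor depending only on the Hodge numbers. Lemma \ref{arr} now yields
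\begin{equation}\label{fund}
\boxed{\ \tb(X_\iota)=c\cdot|\iota(\gamma)|^{-1/(6m)}\cdot\|\beta\|_\iota^{2}\cdot\|\eta\|_\iota^{6+\chi/6}\ }
\end{equation}
where $c>0$ depends only on the Hodge numbers.

\section{Torsion in the Hodge cohomology of smooth models}\label{secloc}

In this section, $O$ is a complete discrete valuation ring with algebraically closed residue field $\kappa$ and with fraction field $K$ of characteristic $0$. We write $\varpi$ for a uniformiser and $\ord$ for the valuation, with $\ord(\varpi)=1$. We let $\CX$ be a smooth projective $O$-scheme whose generic fibre $X$ is a split Calabi-Yau threefold, and we put $a(X):=\#\Pic(X)_{\rm tors}$.

Write $H^{i,q}:=H^q(\CX,\Omega^i_{\CX/O})$. Let $t^{i,q}$ be the length of its torsion submodule and let $\Lambda^{i,q}$ be its largest torsion-free quotient. The quantity we have to understand is
$$
\delta(\CX):=\sum_{i,q}(-1)^{i+q}\,i\,t^{i,q}.
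$$

\begin{prop}\label{key}
Let $\CX'$ be a second such scheme, with generic fibre $X'$. Let $\CK\in D^b(X\times X')$ and $\CK'\in D^b(X'\times X)$ be mutually inverse Fourier-Mukai kernels. Then

{\rm (i)} if $i+q=3$, the map induced by $\CK$ on $\HH_{i-q}(X)=H^q(X,\Omega^i)$ sends $\Lambda^{i,q}(\CX)$ onto $\Lambda^{i,q}(\CX')$;

{\rm (ii)} $\delta(\CX)+2\ord(a(X))=\delta(\CX')+2\ord(a(X'))$.
\end{prop}

The proof occupies the rest of the section.

\subsection{The Hodge lattices}

By Grothendieck duality, the lattices $\Lambda^{i,q}$ and $\Lambda^{3-i,3-q}$ are dual to each other and $t^{i,q}=t^{3-i,4-q}$. In particular
\begin{equation}\label{sumzero}
\sum_{i,q}(-1)^{i+q}t^{i,q}=0.
\end{equation}
The modules $H^{i,0}$ are torsion-free. So is $H^{0,1}$, because $H^0(\CX_\kappa,\CO)=\kappa$. Hence $H^{1,0}=H^{0,1}=0$ and $H^{3,3}\simeq O$.

\begin{lemma}\label{even}
The classes ${\rm c}_1(D_j)$ form a basis of $\Lambda^{1,1}$. There is a morphism from $\CX$ to a product $\CG$ of Grassmannians over $O$, such that the maps $\Pic(\CG)\to\Pic(X)$ and $H^i(\CG,\Omega^i)\to\Lambda^{i,i}$ $(i=0,1,2)$ are surjective.
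\end{lemma}
\beginProof
An integral curve $C\subset X$ satisfies ${\rm c}_1(\CO_C)=0$ and ${\rm c}_2(\CO_C)=-[C]$. So there are $\xi_j\in K_0(X)$ with ${\rm c}_2(\xi_j)=C_j$. The $D_j$ and the $\xi_j$ extend to the regular scheme $\CX$. Their Chern classes give $r$ elements in each of the dual lattices $\Lambda^{1,1}$ and $\Lambda^{2,2}$, with a unimodular pairing matrix. Both families are therefore bases.

Every class in $K_0(\CX)$ can be written $([E_1]-[E_2])\cdot[H]^{-1}$, where the vector bundles $E_1,E_2$ and the line bundle $H$ are globally generated. It is thus pulled back from a product of three Grassmannians. Apply this to the $\xi_j$ and to finitely many generators of $\Pic(\CX)=\Pic(X)$.
\endProof

\begin{lemma}\label{odd}
If $i+q=3$, the image of $\HH_{i-q}(\CX/O)$ in $\HH_{i-q}(X)=H^q(X,\Omega^i)$ is $\Lambda^{i,q}$.
\end{lemma}
\beginProof
Consider the Hochschild-Kostant-Rosenberg spectral sequence $H^{i,q}\Rightarrow\HH_{i-q}(\CX/O)$. Its differentials go from $(i,q)$ to $(i+s-1,q+s)$ with $s\geqslant2$, and they vanish over $K$. If $i+q=3$, the only possible target is the torsion-free module $H^{3,3}$, so $H^{i,q}$ consists of permanent cycles. The terms $H^{i-s,q-s}$ with $s>0$ vanish, since $H^{1,0}=H^{0,1}=0$. Hence $\HH_{i-q}(\CX/O)$ surjects onto the quotient of $H^{i,q}$ by a torsion submodule.
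\endProof

\subsection{A formula for $\delta$ in mixed characteristic}

In this subsection $\kappa$ has characteristic $p>0$. Let $\fS:=W(\kappa)[[z]]$ and let $E(z)\in\fS$ be the Eisenstein polynomial of $\varpi$, of degree $e=\ord(p)$. Consider the graded domain
$$
A:=\fS[u,v]/(uv-E(z)),\qquad\deg u=2,\quad\deg v=-2.
$$
It has a unique maximal homogeneous ideal, so Nakayama's lemma and minimal free resolutions are available for finitely generated graded modules. Two prime ideals play a role. The first is $\fp:=(u,v)$; it is generated by a regular sequence and $A/\fp=O$. The second is $(p)$; we have $A/p=\kappa[[z]][u,v]/(uv-z^e)$, and $A_{(p)}$ is a discrete valuation ring with uniformiser $p$, in which $v$ is invertible.

For a smooth projective $O$-scheme $Z$, let $T_*(Z):=\pi_*{\rm TC}^-(Z/\mathbb S[z];\mZ_p)$ be its $p$-completed topological negative cyclic homology relative to $\mathbb S[z]$, where $z\mapsto\varpi$. We use only the following properties.

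\begin{theor}[Bhatt-Morrow-Scholze]\label{bms}
{\rm (a)} $T_*(\Spec O)=A$, and there is a map of graded $A$-modules $T_*(Z)\to\HH_*(Z/O)$. Its source, its target and the map itself are functorial for Fourier-Mukai kernels over $O$. The action of a kernel depends only on its class in $K_0$, and it does so additively.

{\rm (b)} There is a complex of $A$-modules $\CN(Z)=\bigoplus_{i\in\mZ}\CN^i(Z)$, where $u$ raises and $v$ lowers $i$ by one. It is contravariant in $Z$ and carries a product, and there is a natural multiplicative isomorphism, compatible with the index $i$,
$$
\CN(Z)\otimes^{\bf L}_AO\simeq\bigoplus_iR\Gamma(Z,\Omega^i_{Z/O})[-i].
$$
The $A$-modules $N^j(Z):=H^j(\CN(Z))$ are finitely generated, and vanish for $j<0$ and $j\gg0$. We grade them by placing $H^j(\CN^i(Z))$ in degree $2i-j$.

{\rm (c)} There is a natural spectral sequence of graded $A$-modules, which starts with the $N^j(Z)$ and converges to $T_*(Z)$, filtered decreasingly by $j$. Its differentials have degree $-1$ and raise $j$ by $3,5,7,\dots$ It maps to the Hochschild-Kostant-Rosenberg spectral sequence, compatibly with {\rm (a)} and {\rm (b)}.

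{\rm (d)} Let $\fM^j:=H^j(\CN^0(Z))$. Then $N^j(Z)[1/v]=\fM^j[v^{\pm1}]$ and $\fM^j[1/p]$ is free over $\fS[1/p]$. There is a discrete valuation ring $W\supseteq\fS_{(p)}$ with uniformiser $p$ and a natural isomorphism $\fM^j\otimes_\fS W\simeq H^j_\et(Z_{\mtr K},\mZ_p)\otimes_{\mZ_p}W$.
\end{theor}
\beginProof
See \cite[Sec. 11, in particular Prop. 11.10 and Cor. 11.12]{BMS2}; we indicate how our formulation is read off. The functoriality in (a) is that of any localising invariant of $O$-linear categories. Locally for the quasisyntomic topology, the $p$-completions of ${\rm TC}^-(\cdot/\mathbb S[z])$, ${\rm THH}(\cdot/\mathbb S[z])$ and $\HH(\cdot/O)$ have their homotopy in even degrees. One passes from the first homotopy ring to the second, and then to the third, by dividing out the non-zero-divisors $v$ and $u$. The complex $\CN^i(Z)$ is the cohomology of the sheaf $\pi_{2i}{\rm TC}^-$ on the $p$-adic completion of $Z$, whereas the cohomology of $\pi_{2i}\HH$ is $R\Gamma(Z,\Omega^i)[-i]$. This gives the isomorphism in (b), and (c) is the descent spectral sequence.

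The complex $\CN^0$ is the Frobenius twist of the Breuil-Kisin cohomology of \cite[Th. 1.2]{BMS2}, which is perfect over $\fS$. The cone of $v:\CN^{i+1}\to\CN^i$ is an iterated extension of the $R\Gamma(Z,\Omega^s)[-s]$ with $0\leqslant s\leqslant i$. The map $u:\CN^{i-1}\to\CN^i$ is an isomorphism for $i>\dim Z_K$, because in this range its cones are identified with each other by $v$, and $R\varprojlim_v\CN^i=0$. Finite generation follows. The rest of (d) is \cite[Prop. 4.3 and Th. 1.8]{BMS1}; the ring $W$ consists of the Witt vectors of the tilt of the completion of $\mtr K$.
\endProof

We shall extract two numbers from a graded $A$-module. If $H$ is a finitely generated $O$-module and $\Lambda$ is a lattice in $H_K$, define the integer $[H:\Lambda]$ by
$$
\det H=\varpi^{-[H:\Lambda]}\det\Lambda\quad\textrm{in }\det H_K.
$$
If $\Lambda$ is the image of $H$, this is the length of the torsion of $H$. A \emph{framed module} is a finitely generated graded $A$-module $M$ such that $M_\fp$ is free, together with a lattice $\Lambda_k$ in each $(M/\fp M)_k\otimes K$. The modules $\Tor_1^A(M,O)$ and $\Tor_2^A(M,O)$ then have finite length, and we put
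\begin{gather*}
\ell_k(M):=[(M/\fp M)_k:\Lambda_k]-\len\Tor^A_1(M,O)_k+\len\Tor^A_2(M,O)_k,\\
\ell(M):=\sum_k\ell_k(M),\qquad\theta(M):=\sum_k(-1)^kk\,\ell_k(M).
\end{gather*}
The function $\ell_k$ is additive on short exact sequences which induce exact sequences of the lattices $\Lambda_k$. The number $\theta(M)$ does not depend on $\Lambda_0$. A finitely generated graded module which is killed by a power of $p$ is framed in a unique way.

\begin{lemma}\label{mult}
If $Q$ is such a module, then $\ell(Q)=e\cdot\len_{A_{(p)}}Q_{(p)}$.
\end{lemma}
\beginProof
Both sides are additive and insensitive to shifts of degree. So we may take $Q=A/\fq$, where $\fq$ is a homogeneous prime containing $p$. The number $\ell(Q)$ is the Euler characteristic of the Koszul complex of $(u,v)$ on $Q$. If $\fq=(p)$, the sequence $(u,v)$ is regular on $Q$ and $\ell(Q)=\len(O/p)=e$. Otherwise $Q_{(p)}=0$, and $\fq$ contains an element $z^su^t$ or $z^sv^t$. As $uv\equiv z^e$ modulo $p$, it contains $u$ or $v$. The Koszul complex is then the sum of a complex and of its shift by one, so $\ell(Q)=0$.
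\endProof

From now on we write $N^j:=N^j(\CX)$ and $T_*:=T_*(\CX)$. Let $\nu_j$ be the length over $\mZ_p$ of the torsion of $H^j_\et(X_{\mtr K},\mZ_p)$. Poincar\'e duality and the isomorphism $H^2_\et(X_{\mtr K},\mZ_p)\simeq\Pic(X)\otimes\mZ_p$ give
\begin{equation}\label{nu}
\nu_0=\nu_1=\nu_6=0,\qquad\nu_3=\nu_4,\qquad e\nu_2=e\nu_5=\ord(a(X)).
\end{equation}
Notice also that for $\CG$ as in Lemma \ref{even}, the modules $H^q(\CG,\Omega^i)$ are free and vanish for $q\neq i$. The minimal resolution of $\CN(\CG)$ thus has no terms of odd cohomological degree. Consequently $N^{2i}(\CG)\to H^i(\CG,\Omega^i)$ is surjective, and the spectral sequence (c) of $\CG$ degenerates.

\begin{lemma}\label{struct}
{\rm (i)} $N^j=0$ for $j>6$, and $N^6$ is free on one generator of degree $0$.

{\rm (ii)} $N^j_\fp$ is free and $(N^j/\fp N^j)_{2i-j}\otimes K=H^{i,j-i}\otimes K$. We frame $N^j$ by the lattices $\Lambda^{i,j-i}$.

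{\rm (iii)} For $j\neq3$, we have $N^j=F^j\oplus Q^j$, where $F^j$ is free (and zero for odd $j$), $Q^j$ is killed by a power of $p$, and $Q^j_{(p)}$ has length $\nu_j$. Moreover $\ell(N^j)=e\nu_j$.
\end{lemma}
\beginProof
By (d), the rank of $N^j$ is the Betti number $b_j$. By (b) and Nakayama's lemma, $N^j=0$ for $j>6$ and $N^6/\fp N^6=H^{3,3}$. So $N^6$ is cyclic of rank one, whence (i). The $j$-th term of the minimal resolution of $\CN(\CX)_\fp$ over $A_\fp$ has rank $\sum_i\dim H^{i,j-i}_K=b_j$, which is also the rank of its $j$-th cohomology. Its differentials therefore vanish, whence (ii).

For $j=2i$, choose elements of degree $0$ of $N^j$ which lift a basis of $\Lambda^{i,i}$. This is possible by (i) if $i=3$, and by pull-back from $\CG$ if $i\leqslant2$; for $i=0$ we choose $1$. Let $F^j$ be the free module on these elements. The product $F^j\times F^{6-j}\to N^6\simeq A$ has a matrix with entries in the local ring $\fS$. Modulo $E(z)$, it is a matrix of the perfect pairing $\Lambda^{i,i}\times\Lambda^{3-i,3-i}\to O$. So it is invertible and $F^j\to N^j$ is a split injection. Let $Q^j$ be a graded complement, and let $Q^j:=N^j$ for $j=1,5$.

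By (ii), we have $Q^j_\fp=0$. By (d), $Q^j[1/pv]$ is a summand of rank zero of a free module, so it vanishes. Let $\fq$ be a minimal prime of the support of $Q^j$; it is homogeneous. If $p\notin\fq$, then $v\in\fq$. The only homogeneous primes of $A/v=O[u]$ which avoid $p$ are $(0)$ and $(u)$, so $\fq\subseteq\fp$, a contradiction. Hence a power of $p$ kills $Q^j$. Thus $Q^j_{(p)}$ is the torsion submodule of $N^j_{(p)}$, which has length $\nu_j$ by (d). Finally $\ell(F^j)=0$ by construction, and $\ell(Q^j)=e\nu_j$ by Lemma \ref{mult}.
\endProof

\begin{lemma}\label{diff}
Let $I$ be the image of a differential in the spectral sequence {\rm (c)} of $\CX$. Then $I$ is killed by a power of $p$ and $I_{(p)}=0$.
\end{lemma}
\beginProof
We may assume that the differential starts at $j\in\{0,1,2,3\}$. If $j=0$ or $j=1$, then $I$ is a subquotient of $Q^j$, because $1$ is a permanent cycle; and $\nu_0=\nu_1=0$.

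If $j=2$, the differential is a map $N^2\to N^5=Q^5$. By Lemma \ref{even} and (d), the map $N^2(\CG)_{(p)}\to N^2_{(p)}$ is surjective. Since the spectral sequence of $\CG$ degenerates, $I_{(p)}=0$.

If $j=3$, the differential is a map $N^3\to N^6\simeq A$. If it were non-zero, the even part of $T_*$ would have rank less than $b_0+b_2+b_4+b_6=2r+2$. Now $X$ is split, so there are perfect complexes $\xi_1,\dots,\xi_{2r+2}$ on $\CX$ whose Chern characters form a basis of the even cohomology of $X$. By Riemann-Roch, the integer matrix $(\chi(X,\xi_s\otimes\xi_t))$ is non-singular. View the $\xi_s$ as kernels from $\Spec O$ to $\CX$ and from $\CX$ to $\Spec O$. By (a), they give maps $A^{2r+2}\to T_*\to A^{2r+2}$ of degree $0$, whose composition is this matrix. So the differential is zero.
\endProof

By Lemma \ref{diff}, the spectral sequence degenerates after localisation at $\fp$. Hence $(T_*)_\fp$ is free, and the map in (a) induces an isomorphism $(T_*/\fp T_*)\otimes K\simeq\HH_*(X)$. We frame $T_*$ by the images of the $\HH_k(\CX/O)$. Let $\rho(T_*)$ be the length of the torsion submodule of $(T_{\rm odd})_{(p)}$, where $T_{\rm odd}$ is the part of odd degree. Both $\theta(T_*)$ and $\rho(T_*)$ depend only on the isomorphism class of the arrow $T_*\to\HH_*(\CX/O)$.

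\begin{prop}\label{formula}
We have $\ 2\delta(\CX)+4\ord(a(X))=\theta(T_*)+e\cdot\rho(T_*)$.
\end{prop}
\beginProof
Consider the spectral sequence $\Tor^A_s(N^j,O)\Rightarrow H^{j-s}(\CN(\CX)\otimes^{\bf L}_AO)$. Its terms with $s>0$ have finite length. Taking determinants in the summand of index $i$, we get
$$
\sum_j(-1)^j\ell_{2i-j}(N^j)=\sum_q(-1)^{i+q}t^{i,q}.
$$
Summing over $i$ and using \eqref{sumzero}, we find that $\sum_j(-1)^j\ell(N^j)=0$. If we first multiply by $2i=(2i-j)+j$ and then sum, we therefore obtain
$$
2\delta(\CX)=\sum_j\theta(N^j)+\sum_j(-1)^j(j-3)\,\ell(N^j).
$$
By Lemma \ref{struct} and \eqref{nu}, the last sum is
$$
e(-\nu_2+\nu_4-2\nu_5)=e(\nu_3+\nu_5)-4\ord(a(X)).
$$
Since $N^1_{(p)}=0$, Lemma \ref{diff} gives an exact sequence $0\to N^5_{(p)}\to(T_{\rm odd})_{(p)}\to N^3_{(p)}\to0$. Its first term is torsion, so $\rho(T_*)=\nu_3+\nu_5$.

It remains to show that $\sum_j\theta(N^j)=\theta(T_*)$. Let $I$ be the image of a differential. Its coimage is $I$ with all degrees raised by one. In passing to the next page, this differential thus lowers the sum of the $\theta$'s by
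$$
\sum_k\big((-1)^kk+(-1)^{k+1}(k+1)\big)\ell_k(I)=\pm\ell(I);
$$
here we used that all degrees of $I$ have the same parity. By Lemmas \ref{mult} and \ref{diff}, $\ell(I)=0$. So $\sum_j\theta(N^j)=\sum_j\theta({\rm gr}^jT_*)$. For $k\neq0$, the lattice $\Lambda_k$ of ${\rm gr}^jT_*$ is zero unless $j=3$, and in that case it is the lattice $\Lambda_k$ of $T_*$ by Lemma \ref{odd}. We conclude by the additivity of $\ell_k$.
\endProof

\subsection{Proof of Proposition \ref{key}}

Extend $\CK$ and $\CK'$ to perfect complexes $\widetilde\CK$ and $\widetilde\CK'$ on the regular scheme $\CX\times_O\CX'$. Write $\jmath$ for the inclusion of a special fibre. By the localisation sequence, the class of the composed kernel $\widetilde\CK'\circ\widetilde\CK$ in $K_0(\CX\times_O\CX)$ has the form $[\CO_\Delta]+\jmath_*\xi$. The special fibre of $\CX\times_O\CX\times_O\CX$ has a trivial normal bundle, so on this scheme
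$$
\jmath_*\xi_1\cdot\jmath_*\xi_2=\jmath_*(\xi_1\cdot\jmath^*\jmath_*\xi_2)=0
$$
for all $\xi_1,\xi_2$. Hence $\jmath_*\xi\circ\jmath_*\xi=0$, and the class of $\widetilde\CK'\circ\widetilde\CK$ is invertible under composition. The same holds for $\widetilde\CK\circ\widetilde\CK'$. Therefore $\widetilde\CK$ induces an isomorphism $\HH_*(\CX/O)\simeq\HH_*(\CX'/O)$, and (i) follows from Lemma \ref{odd}.

If $\kappa$ has characteristic $p$, then $\widetilde\CK$ also induces a compatible isomorphism $T_*(\CX)\simeq T_*(\CX')$, and (ii) follows from Proposition \ref{formula}. If $\kappa$ has characteristic $0$, the modules $H^{i,q}$ are free \cite[Th. 5.5]{De} and all four terms of (ii) vanish.\endProof

\section{Proof of Theorem \ref{mainth}}

\subsection{Proof of (A)}

By Orlov's theorem and a specialisation argument (see \cite[Sec. 3.2]{MR}), there are mutually inverse Fourier-Mukai kernels $\CK,\CK'$ between $X_F$ and $X'_F$, for some finite extension $F$ of $L$. Enlarging $F$, we may assume that $X_F$ and $X'_F$ are split.

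The map induced by $\CK$ on Hochschild homology is given in Hodge cohomology by
$$
\Phi(x)=\pi'_*\big(\pi^*(x\cdot\Td(X))\cdot\ch(\CK)\big),
$$
where $\pi,\pi'$ are the two projections (see \cite[Th. 2 and Th. 6]{Ra}). The threefolds have no cohomology in degrees $1$ and $5$, so in degree $3$ only $\ch_3(\CK)$ contributes. Hence for every $\iota:F\hookrightarrow\mC$, the map $\Phi$ agrees on $H^3(X_\iota,\mC)$ with the cohomological Fourier-Mukai transform. The latter is defined over $\mQ$ and preserves the intersection form (see \cite{Ca} and \cite[Sec. 3.2]{MR}). On $H^{3,0}$ and on $H^{2,1}$, the square of the $L^2$-norm is a universal multiple of $|\int x\wedge\mtr x|$. So $\Phi$ is an isometry on these two spaces.

Choose an integer $m$ for which Lemma \ref{arr} holds for both families. Choose $\eta,\beta$ for $X_F$ and let $\eta',\beta'$ be their images under $\Phi$. Let $\gamma,\gamma'\in F^*$ be given by \eqref{gamma}. By \eqref{fund}, we have for every $\iota$
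\begin{equation}\label{ratio}
\big(\tb(X_\iota)/\tb(X'_\iota)\big)^{6m}=|\iota(\gamma'/\gamma)|.
\end{equation}
A change of $\eta$ or $\beta$ multiplies $\gamma$ and $\gamma'$ by the same factor, so $\gamma'/\gamma$ is independent of these choices.

Consider a discrete valuation of $F$ lying over a point of codimension one of $S$. Let $O$ be a complete discrete valuation ring with algebraically closed residue field, which dominates its valuation ring. We apply Section \ref{secloc} to $\CX_O$ and $\CX'_O$. To compute $\ord(\gamma'/\gamma)$, we may take for $\eta$ and $\beta$ generators of $\Lambda^{3,0}$ and $\det\Lambda^{2,1}$. By Lemma \ref{even} and duality, $\varepsilon$ then generates $\bigotimes(\det\Lambda^{i,q})^{(-1)^{i+q}i}$. Hence $\lambda_O$ is generated by $\varpi^{-\delta(\CX_O)}\varepsilon$. Since $\mu$ is an isomorphism over $O$, we get
$$
\ord(\gamma)=-12m\,\delta(\CX_O).
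$$
By Proposition \ref{key}\,(i), $\eta'$ and $\beta'$ generate the corresponding lattices of $\CX'_O$, so the same formula holds for $\gamma'$. Write $a:=a(X_\sigma)$ and $a':=a(X'_\sigma)$. Proposition \ref{key}\,(ii) gives
$$
\ord(\gamma'/\gamma)=24m\ord(a'/a).
$$
It follows that
$$
\alpha:={\rm Norm}_{F/L}\big((a/a')^{24m}\,\gamma'/\gamma\big)
$$
has neither zeros nor poles on $S$, so it is a unit. Put $n:=6m[F:L]$. If $s\in S(\mC)$ comes from an embedding of $L$, the formula in (A) is obtained by multiplying \eqref{ratio} over the extensions $\iota$ of this embedding. Such points are dense in $S(\mC)$ and both sides of the formula are continuous. This proves (A).

\subsection{Proof of (B)}\label{secB}

Let $G$ be the Grassmannian over $\mZ$ of five-dimensional spaces of symmetric $5\times5$ matrices. It has relative dimension $50$. We view matrices as bilinear forms (not as quadratic forms; this matters in characteristic $2$). For a point $P$ of $G$ with values in an algebraically closed field, put
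\begin{align*}
\widetilde X_P&:=\{(x,y)\in\mP^4\times\mP^4\ |\ b(x,y)=0\textrm{ for all }b\in P\},\\
Y_P&:=\{(b,w)\in(P\setminus0)\times\mathbb A^5\ |\ bw=0,\ \adj(b)=ww^t\}/\mathbb G_m.
\end{align*}
Here $\adj$ is the adjugate matrix and $\mathbb G_m$ acts with weight $1$ on $b$ and weight $2$ on $w$. Let $X_P$ be the quotient of $\widetilde X_P$ by the exchange of $x$ and $y$. The scheme $Y_P$ is finite over $\mP(P)$, and the same equations define projective families over $G$.

An \emph{incidence} of $P$ is a pair $([b],\{x,y\})$, where $[b]\in\mP(P)$, $(x,y)\in\widetilde X_P$ and $bx=by=0$. The points $P$ which have no incidence form an open subscheme $S$ of $G$. Over any algebraically closed field, let $I_1$ (resp. $I_2$) be the variety of all $(P,[b],\{x,y\})$ as above with $x=y$ (resp. $x\neq y$). Choose first $\{x,y\}$, then $[b]$, and then $P/\langle b\rangle$ in a Grassmannian $\Gr(4,13)$. We see that $I_1$ and $I_2$ are irreducible, of dimensions
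$$
4+9+36=49\qquad\textrm{and}\qquad8+5+36=49.
$$
Hence $S$ has points in every characteristic.

\begin{lemma}\label{smooth}
The families $X_P$ and $Y_P$ are smooth of relative dimension $3$ over $S$.
\end{lemma}
\beginProof
Let $P$ be a geometric point of $S$. Suppose that $P$ has a base point $x$, i.e. that $(x,x)\in\widetilde X_P$. Then $b\mapsto bx$ sends $P$ into the four-dimensional space $x^\perp$, so it has a kernel and $P$ has an incidence with $x=y$. Thus there is no base point, and the involution of $\widetilde X_P$ is free. A linear relation between the differentials of the five equations of $\widetilde X_P$ at $(x,y)$ is a form $b\in P$ with $bx=by=0$. This proves the assertion for $X_P$.

Let $b\in P\setminus0$ have kernel $U\neq0$. If $\dim U\geqslant3$, the four equations given by $P/\langle b\rangle$ have a common zero on $\mP(U)\times\mP(U)$, and this is an incidence. So $\dim U\leqslant2$. Choose a basis whose last vectors span $U$. Near $b$, a unipotent change of basis turns the universal form into $b'\oplus b''$, where the upper left block $b'$ is invertible and $b''$ is its Schur complement. At $b$ we have $b''=0$, and the differential of $b''$ is the restriction of forms to $U$. The equations of the cone over $Y_P$ become $w=(0,w'')$ and
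\begin{equation}\label{local}
\begin{array}{ll}
\det(b')\adj(b'')=w''(w'')^t&\textrm{if }\dim U=2,\\[2pt]
b''=0,\quad\det(b')=(w'')^2&\textrm{if }\dim U=1.
\end{array}
\end{equation}
This description is valid in the family, so it is enough to show that the differentials of these three (resp. two) equations are independent on the fibre.

If $\dim U=2$, this holds as soon as $P$ surjects onto the symmetric forms on $U$. If it does not, its image is annihilated by a non-zero element of ${\rm Sym}^2U$. Such an element factors as a product $xy$, which gives an incidence.

If $\dim U=1$, then ${\rm d}b''={\rm d}b_{55}$ is non-zero on $P$, since there is no base point. As $w''\neq0$, this suffices in characteristic $\neq2$. In characteristic $2$ we have
$$
{\rm d}\det(b')=\sum_{j\leqslant4}\adj(b')_{jj}\,{\rm d}b_{jj}.
$$
The five diagonal entries are independent linear forms on $P$, because a relation $\sum c_jb_{jj}=0$ would give the base point $(\sqrt{c_j})_j$. Since $b\neq0$ and $b_{55}=0$, the matrix $b'$ is not alternating. Neither is its inverse, so some $\adj(b')_{jj}$ is non-zero. The two differentials are thus independent.
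\endProof

The proof shows that $S(\mC)$ is the set of those $P$ which have no base point and for which $\widetilde X_P$ is a smooth threefold. For such $P$, the threefold $X_P$ is by definition the Reye congruence of $P$. The threefold $Y_P$ is smooth, and it is a double cover of the quintic $\{\det b=0\}\subset\mP(P)$. By \eqref{local}, it is given over the quadrics of rank $4$ by the square root of the discriminant, i.e. by the choice of a ruling. So it is the double quintic symmetroid of \cite[Sec. 2]{HT1}.

We need the following two results.

\begin{theor}[Hosono-Takagi]\label{ht}
For $P\in S(\mC)$, the varieties $X_P$ and $Y_P$ are derived equivalent Calabi-Yau threefolds, with $\pi_1(X_P)\simeq\mZ/2$ and $\pi_1(Y_P)=1$.
\end{theor}
\beginProof See \cite{HT1}, and \cite[Sec. 4]{HT2} for the fundamental groups.\endProof

\begin{theor}[Fang-Lu-Yoshikawa, Eriksson-Freixas i Montplet-Mourougane]\label{odp}
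Let $(Z_t)$ be the restriction to a disc of a flat projective family over an algebraic curve. Suppose that the total space is smooth, that $Z_t$ is a Calabi-Yau threefold for $t\neq0$, and that the singularities of $Z_0$ are $l$ ordinary double points. Then
$$
\log\tb(Z_t)=\frac l6\log|t|^2+{\rm O}(\log\log|t|^{-1})\qquad(t\to0).
$$
\end{theor}
\beginProof See \cite[Th. B]{EFM1}.\endProof

By (A), Lemma \ref{smooth} and Theorem \ref{ht}, there is a unit $\alpha$ on $S$ such that
\begin{equation}\label{reye}
\tb(X_P)/\tb(Y_P)=2^{-4}\sqrt[n]{|\alpha(P)|}\qquad\textrm{for all }P\in S(\mC).
\end{equation}

\begin{lemma}\label{const}
The function $\alpha$ is constant.
\end{lemma}
\beginProof
We work over $\mC$. We first claim that at a general point $(P,[b],\{x,y\})$ of $I_2$:
\begin{itemize}
\item[(1)] the kernel of $b$ is $U:=\langle x,y\rangle$, the only forms in $P$ whose kernel contains $U$ are the multiples of $b$, and the restriction of $P$ to $U$ has dimension $2$;
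\item[(2)] $\widetilde X_P$ has an ordinary double point at $(x,y)$, and $Y_P$ has one at $(b,0)$.
\end{itemize}
Condition (1) is open. It implies that the two germs in (2) are hypersurface singularities, and then (2) is open as well. As $I_2$ is irreducible, one example proves the claim. Let $x,y$ be the first two basis vectors, let $P$ consist of the matrices
$$
\begin{pmatrix}
s_1&0&s_3&s_4&0\\
0&s_2&s_3&s_4&0\\
s_3&s_3&s_0&0&0\\
s_4&s_4&0&s_0&0\\
0&0&0&0&s_0
\end{pmatrix}
$$
and let $b$ be given by $s_0=1$, $s_1=\dots=s_4=0$. Then (1) holds. In the chart $x_1=y_2=1$, the equations of $\widetilde X_P$ reduce to $x_5y_5=x_3^2+x_4^2$. In the chart $s_0=1$, the equations \eqref{local} eliminate $s_1,s_2$ and leave $w_1w_2=s_3^2+s_4^2$. So (2) holds.

Now suppose that $\alpha$ is not constant. Let $\Sigma_1,\Sigma_2\subset G_\mC$ be the closures of the images of $I_1,I_2$. The function $\alpha$ has both zeros and poles on $G_\mC$, and they lie in $\Sigma_1\cup\Sigma_2$. So $\Sigma_1$ and $\Sigma_2$ are distinct prime divisors, and $\alpha$ has non-zero order along $\Sigma_2$. In particular $I_2\to\Sigma_2$ is generically finite.

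A general $P\in\Sigma_2$ thus has no base point and has a finite number $l$ of incidences, all of which satisfy (1) and (2). By (1), each of $[b]$ and $\{x,y\}$ determines the other. By the proof of Lemma \ref{smooth}, every singular point of $X_P$ or $Y_P$ comes from an incidence. Hence the singular loci of $X_P$ and of $Y_P$ both consist of exactly $l$ ordinary double points.

Choose a smooth germ $(P_t)$ of algebraic curve through $P=P_0$, with $P_t\in S(\mC)$ for $t\neq0$ and with a general tangent direction. For each incidence, extend $b$ to a section $b_t\in P_t$. The derivative of $b_t(x,y)$ at $t=0$ is then non-zero. This removes the only relation between the differentials of the equations of $\widetilde X_P$ at $(x,y)$. It also makes the differential of $b''$ surjective, since the restriction of $P$ to $U$ is the hyperplane annihilated by $xy$. So both total spaces are smooth. By Theorem \ref{odp} and \eqref{reye}, we get $\log|\alpha(P_t)|={\rm O}(\log\log|t|^{-1})$. This is absurd, because $\alpha(P_t)$ has a zero or a pole at $t=0$.
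\endProof

Thus $\alpha$ is a rational number. It is a unit on $S$, and $S$ has points in every characteristic, so $\alpha=\pm1$. Now (B) follows from \eqref{reye}.

\subsection{Proof of (C)}\label{secC}

This time let $G$ be the Grassmannian over $\mZ$ of seven-dimensional spaces $P$ of alternating forms in seven variables. Let $X_P\subseteq\Gr(2,7)$ be the scheme of the planes which are isotropic for every $b\in P$. Let $Y_P\subseteq\mP(P)$ be the locus of the forms of rank $\leqslant4$, defined by the Pfaffians of size $6$. Let $S\subseteq G$ be the open subscheme where $\mP(P)$ contains no form of rank $2$ and where both linear sections are transversal. The two families are smooth and projective over $S$, and the smooth Pfaffian-Grassmannian pairs are the $(X_P,Y_P)$ with $P\in S(\mC)$.

Over any field, the forms of rank $4$ are a smooth subvariety of codimension $3$ of $\mP^{20}$, and those of rank $2$ have codimension $10$. By Bertini's theorem, $S$ has points in every characteristic.

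By \cite[Th. 0.3]{BC}, a complex point $P$ lies in $S$ as soon as $X_P$ is a smooth threefold, and $X_P$ and $Y_P$ are then derived equivalent Calabi-Yau threefolds. The complement of $S_\mC$ in $G_\mC$ is therefore the image of the variety of triples $(U,[b],P)$, where $U\in X_P$, $[b]\in\mP(P)$ and $U\subseteq\ker b$. This variety is a tower of Grassmann bundles over $\Gr(2,7)$, so the complement is irreducible. Every unit on $S$ is thus constant, and hence equal to $\pm1$.

It remains to check that $a(X_P)=a(Y_P)=1$, and we may take $P$ general. A general linear section of dimension $\geqslant2$ of a smooth connected quasi-projective variety has the same fundamental group as that variety \cite[Part II, 1.2]{GM}. The variety $\Gr(2,7)$ is simply connected. So is the locus of the forms of rank $4$ in $\mP^{20}$, because the cone over it is an orbit of ${\rm SL}_7(\mC)$ with a connected stabiliser (an extension of ${\rm Sp}_4\times{\rm SL}_3$ by a unipotent group). Hence $X_P$ and $Y_P$ are simply connected, and (C) follows from (A).

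\end{document}
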